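\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ball}{\mathsf{B}}
\newcommand{\eps}{\varepsilon}
\title{Asymptotic geometry of wreath products with arbitrary lamps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study up to quasi-isometry the wreath products $A\wr H$, where $A$ is any non-trivial finitely generated group and $H$ any infinite finitely generated group. We prove that two such groups are quasi-isometric if and only if some quasi-isometry between them is aptolic, that is, treats the lamps and the lamplighter separately. Over $\Z$, this extends the classification of Eskin, Fisher and Whyte to all lamp groups: $A\wr\Z$ and $B\wr\Z$ are quasi-isometric exactly when there are spaces $M_j$ whose consecutive products $M_{j-1}\times M_j$ are uniformly biLipschitz equivalent, alternately, to bounded powers of $A$ and of $B$. An example shows that this can happen although no power of $A$ is biLipschitz equivalent to a power of $B$. Over an arbitrary non-amenable base, the criterion is that the bases are quasi-isometric and that each lamp group is a biLipschitz direct factor of a power of the other.
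\end{abstract}

\tableofcontents

\section{Introduction}

A basic test for our understanding of a construction of groups is to decide when two of its outputs are quasi-isometric. For the wreath product $A\wr H:=\left(\bigoplus_H A\right)\rtimes H$ the problem is delicate, because the geometry of $A \wr H$ depends on more than the quasi-isometry classes of the \emph{lamp group} $A$ and of the \emph{base} $H$. What is true, as noticed by Dyubina \cite{Dyu}, is that it depends only on their biLipschitz classes. Throughout the article, $A,B$ are non-trivial finitely generated groups and $H,K$ are infinite finitely generated groups.

\begin{question}\label{q:main}
Under which conditions is $A\wr H$ quasi-isometric to $B\wr K$?
\end{question}

For finite lamps, the two landmark results are due to Eskin, Fisher and Whyte over two-ended groups, and to Genevois and Tessera over one-ended groups. (Quasi-$\kappa$-to-one maps are defined in Section~\ref{s:prel}.)

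\begin{thm}[\cite{EFWI,EFWII,GT}]\label{thm:known}
Suppose that $A,B$ are finite, and that $H,K$ are either both two-ended or both one-ended and finitely presented.
\begin{itemize}
\item For $H$ amenable, $A\wr H$ and $B\wr K$ are quasi-isometric exactly when there are $r,s\geq1$ with $|A|^r=|B|^s$ and a quasi-$(r/s)$-to-one quasi-isometry $H\to K$.
\item For $H$ non-amenable, they are quasi-isometric exactly when $H,K$ are quasi-isometric and the same primes divide $|A|$ and $|B|$.
\end{itemize}
\end{thm}

In \cite{GThalo}, the one-ended case was extended to bases with the thick bigon property. For infinite lamps, Bensaid, Genevois and Tessera \cite{BGT} proved, under coarse non-separation assumptions on the bases, that $H,K$ must be quasi-isometric and that each lamp group embeds quasi-isometrically in a power of the other. Dumoncel \cite{Dum} classified the wreath products with infinite virtually abelian lamps over virtually abelian groups, and over finitely presented amenable groups that no family of subexponential growth coarsely separates. See \cite{DumThesis} for a recent account.

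In this article we make no assumption on the lamps or on the bases. Following \cite{GT}, we call a quasi-isometry $A\wr H\to B\wr K$ \emph{aptolic} if both it and one of its quasi-inverses have the form $(c,p)\mapsto(\alpha(c),\beta(p))$. We write $X\simeq Y$ when there is a biLipschitz bijection $X\to Y$. The arithmetic of Theorem~\ref{thm:known} will be replaced with the following notions.

\begin{definition}\label{def:main}
We say that $A$ \emph{divides} $B$, and write $A\mid B$, if $A\times M\simeq B$ for some metric space $M$. We say that $A$ and $B$ are \emph{interlaced} if there exist metric spaces $(M_j)_{j\in\Z}$ and a bounded sequence of positive integers $(r_j)_{j \in \Z}$ such that
$$M_{j-1}\times M_j\simeq A^{r_j}\ \text{ for $j$ even},\qquad M_{j-1}\times M_j\simeq B^{r_j}\ \text{ for $j$ odd},$$
with biLipschitz constants independent of $j$.
\end{definition}

Here is our main theorem.

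\begin{thm}\label{thm:main}
Let $A,B$ be non-trivial finitely generated groups and $H,K$ infinite finitely generated groups. Then $A\wr H$ and $B\wr K$ are quasi-isometric if and only if there exists an aptolic quasi-isometry between them. More precisely:
\begin{itemize}
\item[(i)] If $H$ is two-ended, they are quasi-isometric if and only if $K$ is two-ended and $A,B$ are interlaced.
\item[(ii)] If $H$ is non-amenable, they are quasi-isometric if and only if $H,K$ are quasi-isometric and each of $A,B$ divides a power of the other.
\item[(iii)] If $H$ is one-ended, every quasi-isometry $A\wr H\to B\wr K$ is at bounded distance from an aptolic one.
\end{itemize}
\end{thm}

Over a multi-ended base, a given quasi-isometry need not be close to an aptolic one \cite[Section~3.1]{GT}. The content of the first assertion is then that it can be traded for a different map that is aptolic. As a sample consequence, if $A\wr\Z$ and $B\wr\Z$ are quasi-isometric, then so are $A\wr\Z^d$ and $B\wr\Z^d$ for every $d$: normalise $\alpha$ so that $\alpha(1)=1$ and apply it along parallel lines.

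If $A^r\simeq B^s$ for some $r,s\geq1$, then $A$ and $B$ are interlaced, since one can take for $M_j$ alternately $A^r$ and a point. For finite groups the converse holds, and Theorem~\ref{thm:known} suggests that $A^r\simeq B^s$ should be necessary over every amenable base. This is false.

\begin{thm}\label{thm:example}
Let $A:=\Z_2\wr\Z$ and $B:=A\times\Z_3$. Then $A\wr\Z^d$ and $B\wr\Z^d$ are quasi-isometric for every $d\geq1$, but $A^r\not\simeq B^s$ for all $r,s\geq1$.
\end{thm}

\paragraph{Amenable bases.} When $H$ is amenable and one-ended, Theorem~\ref{thm:main} reduces Question~\ref{q:main} to the existence of a local biLipschitz recoding of the lamps (Lemma~\ref{lem:aptolic}). For arbitrary lamps, we do not know how to split this condition into one on the lamps and one on the bases; see Question~\ref{q:last}. We can do so in many cases. Call $A$ \emph{paradoxical} if $A^{k+1}\mid A^k$ for some $k \geq 1$. All the powers of $A$ then divide $A^k$, so this never happens if $A$ is finite or has finite asymptotic dimension. Set
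$$\log_AB:=\sup\{j/k \ :\ A^j \text{ divides } B^k\}.$$

\begin{thm}\label{thm:amenable}
Assume that $H$ is amenable and that $A$ is not paradoxical. If $A\wr H$ and $B\wr K$ are quasi-isometric, then $\log_AB\cdot\log_BA=1$ and there exists a quasi-$(\log_AB)$-to-one quasi-isometry $H\to K$. When $A^r\simeq B^s$, the two wreath products are quasi-isometric if and only if there exists a quasi-$(r/s)$-to-one quasi-isometry $H\to K$.
\end{thm}

\begin{cor}\label{cor:same}
If $A$ is not paradoxical, then $A\wr H$ and $A\wr K$ are quasi-isometric if and only if $H\simeq K$.
\end{cor}

\begin{cor}\label{cor:Carnot}
Assume that $H$ is amenable and that $A,B$ are both finite or both lattices in Carnot groups. Then $A\wr H$ and $B\wr K$ are quasi-isometric if and only if there are $r,s\geq1$ with $A^r\simeq B^s$ and a quasi-$(r/s)$-to-one quasi-isometry $H\to K$. For lattices in Carnot groups $\mathbb A,\mathbb B$, the condition $A^r\simeq B^s$ means that the Lie groups $\mathbb A^r$ and $\mathbb B^s$ are isomorphic.
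\end{cor}

In particular, Theorem~\ref{thm:known} holds over all infinite finitely generated groups. (The version for lamplighter graphs proved in \cite{GT} is not considered here.)

\paragraph{Finding the projection.} The arguments of \cite{GT,GThalo,BGT} recognise the cosets of the base. We recognise the lamps instead. In Section~\ref{s:proj}, we show that a topological square in an asymptotic cone of $B\wr K$ is either vertical or horizontal, which is a counterpart of the embedding theorem of \cite{GT}. The commutation of distant lamps then forces squares made of lamps to stay vertical. Hence quasi-isometries respect the projections onto the bases up to a sublinear error, and a marking argument makes this error bounded.

\paragraph{Straightening.} Over a multi-ended base, this only yields product decompositions of the lamp groups up to quasi-isometry, whereas we need bijections. The obstruction is a defect in Hall's marriage condition. In Section~\ref{s:straight} we show that the defects occurring at different places of the base multiply, and that their product is bounded. So they vanish in a limit. This is in the spirit of Cooper's measure-linear pieces \cite[Appendix]{FM}, used in \cite{Dym}. Over $\Z$, the spaces $M_j$ come from a coarse version of the ``stairs'' introduced by Kari \cite{Kari} for reversible cellular automata.

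\section{Preliminaries}\label{s:prel}

\paragraph{2.1. Metric spaces.} Finitely generated groups carry word metrics, and products carry the sum metric. We denote by $\Ball(x,r)$ a closed ball and by $S^{+r}$ the $r$-neighbourhood of $S$. Between spaces with integer distances, a bijective quasi-isometry is biLipschitz, with controlled constant. A space has \emph{bounded geometry} if, for each radius, its balls have bounded cardinality. It is then \emph{amenable} if, for all $r,\eps>0$, some non-empty finite set $S$ satisfies $|S^{+r}|\leq(1+\eps)|S|$. This is a quasi-isometry invariant, and a product is amenable if and only if both factors are. A quasi-isometry $\beta$ between two groups is \emph{quasi-$\kappa$-to-one} if $\big|\kappa|V|-|\beta^{-1}(V)|\big|\leq C|V^{+1}\setminus V|$ for some $C$ and all finite sets $V$.

We use the \emph{marriage theorem} in the following form. In a locally finite bipartite graph, if every finite set $X$ of left vertices has at least $|X|$ neighbours, then some matching covers the left vertices. Moreover, the union of a matching covering the left vertices and of a matching covering the right vertices contains a perfect matching.

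\begin{thm}[\cite{Why,GTscaling}]\label{thm:Whyte}
A quasi-isometry between non-amenable groups is at bounded distance from a bijection. If $\beta:H\to K$ is quasi-$(r/s)$-to-one, there are partitions $H=\bigsqcup U_i$ and $K=\bigsqcup V_i$ into uniformly bounded sets such that $|U_i|=r$, $|V_i|=s$, and $V_i$ is uniformly close to $\beta(U_i)$.
\end{thm}

\paragraph{2.2. Wreath products.} Given a pointed metric space $M$ and a set $X$, let $M^{(X)}$ be the set of finitely supported maps $X\to M$, with the $\ell^1$-metric. As in \cite{GT}, a point $(c,p)\in A\wr H$ consists of a \emph{colouring} $c\in A^{(H)}$ and an \emph{arrow} $\pi(c,p):=p$. Along an edge, either the arrow moves to a neighbour or the colour under the arrow is right-multiplied by a generator of $A$. Restrictions of colourings are extended by the trivial colour. The following remark will be used constantly. The endpoints of a path whose arrow stays in $U$ have the same colours outside $U$. Conversely, if $U$ is connected, two points with arrows in $U$ and the same colours outside $U$ are joined by such a path.

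\paragraph{2.3. Local isomorphisms.} Let $M,M'$ be pointed metric spaces and $\beta:H\to K$ a quasi-isometry. A \emph{local isomorphism over $\beta$} is a biLipschitz bijection $\alpha:M^{(H)}\to M'^{(K)}$ for which there is an $R$ such that, for all $c\neq c'$, the sets $\beta(\{c\neq c'\})$ and $\{\alpha(c)\neq\alpha(c')\}$ are at Hausdorff distance at most $R$. Such maps can be composed and inverted. The next lemma is the analogue of \cite[Proposition~3.1]{GT}; see also \cite{Dum}.

\begin{lemma}\label{lem:aptolic}
The map $(c,p)\mapsto(\alpha(c),\beta(p))$ is an aptolic quasi-isometry $A\wr H\to B\wr K$ if and only if $\beta$ is a quasi-isometry and $\alpha$ is a local isomorphism over $\beta$.
\end{lemma}

\begin{proof}
If $\alpha$ is a local isomorphism and $\bar\beta$ is a quasi-inverse of $\beta$, then $(\alpha,\beta)$ and $(\alpha^{-1},\bar\beta)$ send edges to pairs at bounded distance, and they are quasi-inverse to each other. Conversely, let $(\alpha,\beta)$ and $(\bar\alpha,\bar\beta)$ be quasi-inverse quasi-isometries. Then so are $\beta$ and $\bar\beta$. The colourings $\bar\alpha\alpha(c)$ and $c$ agree outside a ball of fixed radius with arbitrary centre, so they are equal, and by symmetry $\bar\alpha=\alpha^{-1}$. If $c,c'$ differ by one generator at $x$, then $\alpha(c),\alpha(c')$ are at bounded distance and differ only near $\beta(x)$. Concatenating such steps, for $\alpha$ and for $\alpha^{-1}$, gives the conclusion.
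\end{proof}

\begin{lemma}\label{lem:divide}
Let $\alpha:A^{(H)}\to B^{(K)}$ be a local isomorphism over $\beta$ with constant $R$, and let $U\subset H$, $V\subset K$ be finite. If $\beta(U)^{+R}\subset V$, then $A^U\mid B^V$. If $\beta^{-1}(V^{+R})\subset U$, then $B^V\mid A^U$.
\end{lemma}

\begin{proof}
In the first case, $\alpha^{-1}(B^V)\simeq B^V$ is invariant under all changes of colours on $U$, so it is isometric to a product $A^U\times M$. In the second case, argue with $\alpha(A^U)$.
\end{proof}

\section{Quasi-isometries preserve the projection}\label{s:proj}

Call $A\wr H$ \emph{exceptional} if $A$ is finite and $H$ is two-ended. This section is devoted to the following statement.

\begin{thm}\label{thm:proj}
Let $\Phi:A\wr H\to B\wr K$ be a quasi-isometry, where $A\wr H$ is not exceptional. Then $B\wr K$ is not exceptional, and $\pi\circ\Phi$ is at bounded distance from $\beta\circ\pi$ for some quasi-isometry $\beta:H\to K$.
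\end{thm}

We fix a quasi-inverse $\Psi$ and an integer $L \geq 1$ such that $\Phi,\Psi$ are $L$-Lipschitz and $\Psi\Phi,\Phi\Psi$ are within $L$ of the identities. We set $h:=\pi\circ\Phi$. The hypothesis enters only through the next lemma.

\begin{lemma}\label{lem:room}
If $A\wr H$ is not exceptional, then for every integer $R\geq1$ there are colourings $n_i$, $0\leq i\leq R^2/2$, supported in $\Ball(1,R)$, with $n_0=1$, such that $(n_i,1)$ and $(n_j,1)$ are at distance at least $|i-j|$ and are joined by a path of length at most $3|i-j|+3R$ whose arrow stays in $\Ball(1,R)$.
\end{lemma}

\begin{proof}
If $A$ is infinite, let the colour at $1$ follow a geodesic ray. Otherwise $H$ is not virtually cyclic, so its sphere of radius $k$ has more than $k$ elements \cite{WD}, and $|\Ball(1,R)|\geq R^2/2$. Order this ball by a depth-first search of a geodesic spanning tree rooted at $1$. Let $n_i$ be equal to a fixed generator on the first $i$ vertices. For $i<j$, the search passes from the $(i+1)$th vertex to the $j$th in at most $2(j-i)+R$ steps, whence the bound.
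\end{proof}

\subsection{Squares in asymptotic cones}

Fix a non-principal ultrafilter $\omega$, scales $\lambda_k\to\infty$ and basepoints in $A\wr H$. Let $\mathcal G,\mathcal G',\mathcal H,\mathcal K$ be the corresponding asymptotic cones of $A\wr H$, $B\wr K$, $H$, $K$. We keep the names $\Phi,\pi,h$ for the induced maps, so that $\Phi:\mathcal G\to\mathcal G'$ is an $L$-biLipschitz homeomorphism.

For $y\in K$, $\rho\geq0$ and $w=(e,q)$, $w'=(e',q')$ in $B\wr K$, set
$$\delta_{y,\rho}(w,w'):=d\big((e|_{\Ball(y,\rho)},y),\,(e'|_{\Ball(y,\rho)},y)\big).$$
This pseudo-metric is non-decreasing in $\rho$. From the description of paths, we have
\begin{align}
\delta_{y,\rho}(w,w')&\leq d(w,w')+2\rho; \label{eq:1}\\
d(w,w')&\leq\delta_{y,\rho}(w,w')+2\rho \quad\text{if } \{q,q'\}\cup\{e\neq e'\}\subset\Ball(y,\rho); \label{eq:2}\\
d(w,w')&\leq(\delta_{q,\rho}+\delta_{q',\rho})(w,w')+d(q,q') \quad\text{if } \{e\neq e'\}\subset\{q,q'\}^{+\rho}. \label{eq:3}
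\end{align}
For $y=(y_k)\in\mathcal K$ and $w=(w_k)$, $w'=(w'_k)$ in $\mathcal G'$, set
$$\delta_y(w,w'):=\lim_{\eps\to0}\ \lim_\omega\ \lambda_k^{-1}\,\delta_{y_k,\eps\lambda_k}(w_k,w'_k).$$
By \eqref{eq:1} and monotonicity, this does not depend on the representatives, and it defines a pseudo-metric $\delta_y\leq d$ on $\mathcal G'$.

\begin{fact}\label{fact:delta}
Let $y\in\mathcal K$ and $w,w'\in\mathcal G'$.
\begin{itemize}
\item[(a)] Suppose that $d(w,w')<d(\pi(w),y)$, or that $w,w'$ lie in a connected set disjoint from $\pi^{-1}(y)$. Then, for some $\eps>0$, the colourings of $w_k,w_k'$ agree on $\Ball(y_k,\eps\lambda_k)$ for $\omega$-almost every $k$. In particular $\delta_y(w,w')=0$.
\item[(b)] If $w,w'$ lie in a connected subset of $\pi^{-1}(y)$, then $\delta_y(w,w')=d(w,w')$.
\end{itemize}
\end{fact}

\begin{proof}
The colourings of $w_k,w'_k$ agree outside $\Ball(\pi(w_k),d(w_k,w'_k))$, which gives the first case of (a). So the conclusion of (a) defines an equivalence relation with open classes on $\mathcal G'\setminus\pi^{-1}(y)$, and the second case follows. In (b), join $w$ to $w'$ by a finite $(\eps/2)$-chain in $\pi^{-1}(y)$. The colourings of $w_k,w_k'$ then agree outside $\Ball(y_k,\eps\lambda_k)$ almost surely. Apply \eqref{eq:2} and let $\eps\to0$.
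\end{proof}

\begin{lemma}\label{lem:square}
Let $f:\Pi\to\mathcal G'$ be a continuous injection, where $\Pi=[0,T]^2$ or $[0,\infty)^2$. Then either $\pi\circ f$ is constant, or else every $\delta_y$ vanishes on $f(\Pi)$ and $\pi$ is isometric on $f(\Pi)$.
\end{lemma}

\begin{proof}
It is enough to treat a compact square, which we identify with its image. Assume that $\pi$ is not constant on $\Pi$. Fix $y\in\mathcal K$ and a component $O$ of the non-empty open set $\Pi\setminus\pi^{-1}(y)$. By Fact~\ref{fact:delta}(a) and continuity, $\delta_y$ vanishes on $\overline O$.

Suppose that $\overline O\neq\Pi$, and let $O'$ be a component of $\Pi\setminus\overline O$. The closed sets $\overline{O'}$ and $\Pi\setminus O'$ are connected and cover $\Pi$. Since a square is unicoherent, their intersection $\partial O'$ is connected. It lies in $\partial O\subset\pi^{-1}(y)$, so it has at most one point by Fact~\ref{fact:delta}(b). But $\partial O'$ separates $O'$ from $O$, and a square has no cut point. Hence $O$ is dense. Consequently, for every $y$, the set $\Pi\setminus\pi^{-1}(y)$ is connected and $\delta_y$ vanishes on $\Pi$.

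Now let $w,w'\in\Pi$ and $\eps>0$. Almost surely, the colourings of $w_k,w'_k$ agree outside $\{\pi(w_k),\pi(w'_k)\}^{+\eps\lambda_k}$. Indeed, a sequence of other sites where they differ would define a point $y\in\mathcal K\setminus\{\pi(w),\pi(w')\}$, contradicting Fact~\ref{fact:delta}(a) for the connected set $\Pi\setminus\pi^{-1}(y)$. By \eqref{eq:3}, $d(w,w')\leq d(\pi(w),\pi(w'))$.
\end{proof}

\subsection{Lamp planes}

Let $u=(c_k,p_k)\in\mathcal G$ and $R_k:=\lceil\lambda_k^{2/3}\rceil$. Choose two disjoint balls $\Ball(x_k,R_k)$ and $\Ball(x'_k,R_k)$ at distance $O(R_k)$ from $p_k$, and call their union the \emph{window}. For $s=(s_1,s_2)\in[0,\infty)^2$ and $z=(z_k)\in\mathcal G$, define $z[s]\in\mathcal G$ by overwriting the colouring of $z_k$, on the window, with
$$c_k\cdot(x_k\cdot n_{\lfloor s_1\lambda_k\rfloor})\cdot(x'_k\cdot n_{\lfloor s_2\lambda_k\rfloor}).$$
Here the $n_i$ are given by Lemma~\ref{lem:room} for $R_k$, and $x\cdot n$ is the translate of $n$ by $x$. As $R_k=o(\lambda_k)$ and $\lambda_k=o(R_k^2)$, this makes sense for large $k$, and:
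\begin{itemize}
\item $u[0]=u$, $\pi(z[s])=\pi(z)$, and $d(z[s],z'[s])\leq d(z,z')$ for all $z,z'$;
\item if $\pi(z)=\pi(u)$, then $\|s-s'\|_1\leq d(z[s],z[s'])\leq3\|s-s'\|_1$.
\end{itemize}
The maps $s\mapsto z[s]$ with $\pi(z)=\pi(u)$ form a \emph{family of lamp planes at $u$}. Given another point $w$, we can build a family $t\mapsto z\langle t\rangle$ at $w$ whose window is disjoint from the first one, by picking among balls spaced along a geodesic ray. The two operations then commute.

A lamp plane is \emph{vertical over $y$} if $h$ is constant equal to $y$ on it, and \emph{horizontal} if $h$ is not constant on it. We abbreviate $\delta_y(\Phi z,\Phi z')$ as $\delta_y(z,z')$. By Lemma~\ref{lem:square}, on a horizontal plane all the $\delta_y$ vanish and $h$ is a biLipschitz embedding.

We can already see that $B\wr K$ is not exceptional. Otherwise $\delta_{y,\rho}=O(\rho)$, so $\delta_y=0$, and Fact~\ref{fact:delta}(b) excludes vertical planes; and $\mathcal K$ is a line, which excludes horizontal planes.

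\begin{claim}\label{claim:parallel}
If one plane of a family is vertical over $y$, then they all are.
\end{claim}

Indeed, if $z[\cdot]$ is vertical over $y$, then $\delta_y(z[0],z[s])$ is unbounded by Fact~\ref{fact:delta}(b). So is $\delta_y(z'[0],z'[s])$, because $d(z[s],z'[s])$ is bounded. Hence $z'[\cdot]$ is neither horizontal nor vertical over another point.

\begin{claim}\label{claim:vertical}
Every lamp plane is vertical.
\end{claim}

Suppose that the planes of a family at $u$ are horizontal, and set $y:=h(u)$. As $B\wr K$ is not exceptional, $\mathcal G'$ contains a lamp plane through $\Phi(u)$. So, by Fact~\ref{fact:delta}(b), there exists $w\in\mathcal G$ with $\delta_y(u,w)>0$. Set $D:=L\,d(u,w)$, and take a family $\langle\cdot\rangle$ at $w$ commuting with $[\cdot]$.

Choose $s$ with $d(h(u[s]),y)>3D$. Then $d(h(w),y)\leq D$ and $d(h(w[s]),y)>2D$. The planes $t\mapsto w\langle t\rangle$ and $t\mapsto w[s]\langle t\rangle$ pass through $w$ and $w[s]$ respectively, so both are horizontal by Claim~\ref{claim:parallel}. Choose $t$ such that $h(w\langle t\rangle)$ and $h(w[s]\langle t\rangle)$ are at distance $>D$ from $y$. Consider the sequence
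$$u,\quad u[s],\quad w[s],\quad w[s]\langle t\rangle,\quad u[s]\langle t\rangle,\quad u\langle t\rangle,\quad w\langle t\rangle,\quad w.$$
The first, third, fifth and seventh steps take place in horizontal planes; for the fifth, note that $u\langle t\rangle[0]=u\langle t\rangle$. The images under $\Phi$ of the other three steps have length at most $D$ and an endpoint whose arrow is at distance $>D$ from $y$. Thus $\delta_y$ vanishes on every step, and $\delta_y(u,w)=0$. This contradiction proves the claim.

\begin{prop}\label{prop:sublinear}
For every $\eps>0$ there exists $C_\eps$ such that, for all $u,v\in A\wr H$,
$$d(h(u),h(v))\leq L\,d(\pi(u),\pi(v))+\eps\, d(u,v)+C_\eps.$$
\end{prop}

\begin{proof}
By moving the arrow of $v$, we reduce to the case $\pi(u)=\pi(v)$. If the estimate fails, then some asymptotic cone contains two points $u,v$ with $\pi(u)=\pi(v)$ and $h(u)\neq h(v)$. Take commuting families $[\cdot]$ at $u$ and $\langle\cdot\rangle$ at $v$. By the two claims, they are vertical over $h(u)$ and $h(v)$ respectively. But $u\langle0\rangle=u\langle0\rangle[0]$ lies in a plane of each family.
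\end{proof}

\subsection{From a sublinear error to a bounded error}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
We have seen that $B\wr K$ is not exceptional, so Proposition~\ref{prop:sublinear} also applies to $\Psi$. Taking $\eps=1/(2L)$, we find $L_1$ such that
\begin{equation}\label{eq:leaf}
d(p,p')\leq L_1\big(d(h(c,p),h(c,p'))+1\big)\quad\text{for all }c,p,p'.
\end{equation}
Move the arrow from $p$ to $p'$ along a geodesic. The colours of the image in $\Ball(y,\rho)$ can change only while $h$ is within $\rho+L$ of $y$. By \eqref{eq:leaf}, this happens inside a segment of length at most $L_1(2\rho+2L+1)$. So \eqref{eq:1} provides $L_2$ such that
\begin{equation}\label{eq:cross}
\delta_{y,\rho}(\Phi(c,p),\Phi(c,p'))\leq L_2\rho\quad\text{for all }c,p,p',y\text{ and }\rho\geq1.
\end{equation}

We now build a marker. Let $n$ be the last colouring given by Lemma~\ref{lem:room} for a radius $R_0$. Every $u\in A\wr H$ is joined to $un$ by a path of length at most $5R_0^2$ whose arrow stays within $R_0$ of $\pi(u)$. Set $\rho:=LR_0+5\eps R_0^2+C_\eps+L$. By Proposition~\ref{prop:sublinear},
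\begin{itemize}
\item[$(\ast)$] the ball $\Ball(h(u),\rho)$ contains $h(un)$ and all the sites where the colourings of $\Phi(u)$ and $\Phi(un)$ differ.
\end{itemize}
On the other hand, $d(\Phi(u),\Phi(un))\geq\lfloor R_0^2/2\rfloor/L-2$. Choosing $\eps$ small and then $R_0$ large, we deduce from \eqref{eq:2} that
\begin{equation}\label{eq:marker}
\delta_{h(u),\rho}(\Phi(u),\Phi(un))>4L_2\rho\quad\text{for every }u.
\end{equation}
Fix an integer $R>R_0+L_1(4\rho+L+1)$.

\begin{claim}\label{claim:component}
If $c,c'$ agree outside a component $E$ of $H\setminus\Ball(x,R)$, then $h(c,x)$ and $h(c',x)$ are at distance at most $2\rho$.
\end{claim}

Set $y:=h(c,x)$. Let $(c_j,p_j)$ be a path with arrows in $E$, starting with the colouring $c$ and ending with $c'$. Define $\tilde c_j$ by $(\tilde c_j,x)=(c_j,x)n$. Then $(\tilde c_j,p_j)$ is also a path. We show by induction on $j$ that $d(h(c_j,x),y)\leq2\rho$, and that the colours of $\Phi(c_j,p_j)$ and $\Phi(\tilde c_j,p_j)$ on $\Ball(y,\rho)$ are the same as for $j=0$.

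Assume this for $j$. By $(\ast)$, $h(\tilde c_j,x)$ is within $3\rho$ of $y$. By \eqref{eq:leaf} and the choice of $R$, both $h(c_j,p_j)$ and $h(\tilde c_j,p_j)$ are at distance $>\rho+L$ from $y$. So the next step changes no colour in $\Ball(y,\rho)$. Combining \eqref{eq:marker} for $u=(c,x)$ with four applications of \eqref{eq:cross}, we get $\delta_{y,\rho}(\Phi(c_{j+1},x),\Phi(\tilde c_{j+1},x))>0$. By $(\ast)$, the ball $\Ball(h(c_{j+1},x),\rho)$ meets $\Ball(y,\rho)$. This completes the induction and proves the claim.

The complement of $\Ball(x,R)$ has at most $|\Ball(1,R+1)|$ components. Hence $h(c,x)$ and $h(c',x)$ are uniformly close whenever $c=c'$ on $\Ball(x,R)$. They are also uniformly close when $c=c'$ outside $\Ball(x,R)$: apply the previous case at a point $x'$ with $d(x,x')=2R+1$, and use that $h$ is Lipschitz. Therefore $h(c,x)$ is always uniformly close to $\beta(x):=h(1,x)$. The same argument for $\Psi$ gives a Lipschitz quasi-inverse of the Lipschitz map $\beta$.
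\end{proof}

\section{Straightening quasi-isometries}\label{s:straight}

\subsection{Generalities and one-ended bases}

In all of Section~\ref{s:straight}, $A\wr H$ and $B\wr K$ are quasi-isometric and not exceptional. By Theorem~\ref{thm:proj}, after a bounded perturbation and an increase of $L$, we can write
$$\Phi(c,p)=(\phi_p(c),\beta(p)),\qquad\Psi(e,q)=(\psi_q(e),\bar\beta(q)),$$
where $\beta,\bar\beta$ are quasi-inverse quasi-isometries. Fix $R$ such that $d(\beta(p),y)\leq L$ implies $p\in D_y:=\Ball(\bar\beta(y),R)$. Along a path whose arrow avoids $D_y$, the colour $\phi_p(c)(y)$ is constant.

\begin{lemma}\label{lem:local}
There is a constant $C_1$, depending only on $H,L,R$, such that for all $c,c',p,p',y$,
$$d\big(\phi_p(c)(y),\phi_{p'}(c')(y)\big)\leq C_1\big(1+d(c|_{D_y},c'|_{D_y})\big).$$
\end{lemma}

\begin{proof}
The set $H\setminus D_y$ has boundedly many components. Join $(c,p)$ to $(c',p')$ by a path that recolours each of them in a single visit. This can be done so that the number of edges with an arrow in $D_y$ is at most $d(c|_{D_y},c'|_{D_y})$ plus a constant. Each of these edges moves the colour at $y$ by at most $L$, and the other edges do not move it.
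\end{proof}

\begin{prop}\label{prop:oneended}
If $H$ is one-ended, then $\Phi$ is at bounded distance from an aptolic quasi-isometry.
\end{prop}

\begin{proof}
There is an $R'$ such that any two points outside a ball of radius $R'$ in $H$ are joined by a path avoiding the concentric ball of radius $R$. So $\phi_p(c)(y)$ has the same value, say $\alpha(c)(y)$, for all $p\notin\Ball(\bar\beta(y),R')$. For each $p$, the colourings $\alpha(c)$ and $\phi_p(c)$ differ only in a ball of bounded radius about $\beta(p)$, and by bounded amounts according to Lemma~\ref{lem:local}. Thus $\Phi$ is close to $(\alpha,\beta)$. Since $K$ is one-ended too, the same applies to $\Psi$.
\end{proof}

\subsection{Infinitely-ended bases}

\begin{prop}\label{prop:manyends}
If $H$ has infinitely many ends, then $A$ divides a power of $B$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:Whyte}, $\beta$ is close to a bijection. Relabelling $K$ through this bijection, we may assume that $K=H$, $\beta=\bar\beta=\mathrm{id}$ and $R=L$. Let $n\in A^{(H)}$ act on $A\wr H$ by the isometry $(c,p)\mapsto(nc,p)$, and set
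$$T_n:=\Phi\circ n\circ\Psi,\qquad T_n(e,p)=(t_{n,p}(e),p).$$
Set $\ell:=L^2+L$. Each $T_n$ is $\ell$-Lipschitz and $T_{n^{-1}}T_n$ is within $\ell$ of the identity. So the fibres of the maps $t_{n,p}$ have cardinality at most some constant $N$. By Lemma~\ref{lem:local}, with $C:=C_1+L$,
\begin{equation}\label{eq:near}
d\big(t_{n,p}(e)(y),e(y)\big)\leq C\quad\text{whenever $n$ is trivial on }\Ball(y,L).
\end{equation}
Also, if $U$ is connected and contains $p$ and $\operatorname{supp}(n)$, then
\begin{equation}\label{eq:support}
t_{n,p}(e)=e\quad\text{outside }U^{+L}.
\end{equation}

Let $D$ be a ball centred at $1$ whose complement has at least three infinite components. Call \emph{branches} the translates of these components. The complement of a branch is connected. Every branch contains two disjoint branches, as one sees by translating $D$ deep inside it. Hence some infinite component $F$ of $H\setminus D$ has infinitely many pairwise disjoint translates $g_iF$.

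Set $Z:=D^{+\ell}$, and let $\mathcal N \leq A^{(H)}$ be the group of colourings supported in $F\setminus Z^{+L}$. Since $H\setminus F$ is connected, for $p\notin F$ the restriction of $t_{n,p}(e)$ to $F\setminus Z$ depends only on $n$ and $e|_F$. So, for $n\in\mathcal N$, we can define $\tau_n:B^{(F)}\to B^{(F)}$ by
$$\tau_n(e|_F):=t_{n,p}(e)\text{ on }F\setminus Z,\qquad\tau_n(e|_F):=e\text{ on }F\cap Z.$$
When $\tau_n$ is extended by the identity outside $F$, it differs from $t_{n,1}$ only on $Z$, and by at most $C$ at each site, by \eqref{eq:near} and \eqref{eq:support}. For $\mathcal S\subset B^{(F)}$, let $\mathcal S^+$ be the set of colourings obtained from $\mathcal S$ by moving each colour on $F\cap Z$ by at most $C$.

\begin{claim}\label{claim:Hall}
Up to increasing $C$, or replacing $(\Phi,\Psi)$ with another pair with the same properties, $|\mathcal S|\leq|\tau_n(\mathcal S)^+|$ for every $n\in\mathcal N$ and every finite $\mathcal S\subset B^{(F)}$.
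\end{claim}

The fibres of the maps $\tau_n$ have bounded cardinality. So, if $B$ is non-amenable, it is enough to increase $C$. Assume that $B$ is amenable. Define $\mathcal N_i$, $\tau^i_n$ and the operation $^+$ as above for the branch $g_iF$, and set
$$\eta_i:=\sup\left\{|\mathcal S|\,/\,|\tau^i_n(\mathcal S)^+| \ :\ n\in\mathcal N_i,\ \mathcal S\subset B^{(g_iF)}\text{ finite and non-empty}\right\}.$$
Let $I$ be a finite set of indices, and choose $n_i,\mathcal S_i$ for $i\in I$. Set $n:=\prod n_i$. Pick a point $p$ outside the $g_iF$, $i\in I$, and a finite connected set $U$ containing $p$ and $\operatorname{supp}(n)$. Let $Y:=U^{+L}\setminus\bigcup_{i\in I}g_iF$. By amenability, there is a non-empty finite set $\mathcal F\subset B^Y$ whose $C|Y|$-neighbourhood $\mathcal F'$ satisfies $|\mathcal F'|\leq2|\mathcal F|$.

The points $n\Psi(e,p)$ and $n_i\Psi(e,p)$ are joined by a path whose arrow avoids $g_iF$. So $t_{n,p}(e)$ and $t_{n_i,p}(e)$ agree on $g_i(F\setminus Z)$. At the sites lying in no $g_i(F\setminus Z)$, $i \in I$, we can apply \eqref{eq:near} and \eqref{eq:support}. Therefore
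$$t_{n,p}\Big(\mathcal F\times\prod_{i\in I}\mathcal S_i\Big)\subset\mathcal F'\times\prod_{i\in I}\tau^i_{n_i}(\mathcal S_i)^+.$$
Counting gives $\prod_{i\in I}\eta_i\leq2N$ for every $I$, hence $\limsup\eta_i\leq1$.

Now view $g_i$ as an element of $A\wr H$ and set $g'_i:=\Phi(g_i)$. The pairs $(g_i'^{-1}\Phi g_i,\ g_i^{-1}\Psi g'_i)$ preserve arrows and have the same constant $L$, and their first members fix the identity. A subsequence converges pointwise to a pair with the same properties. For the $i$th pair, the inequality of the claim holds over $F$ up to the factor $\eta_i$. For given $n$ and $\mathcal S$, the set $\tau_n(\mathcal S)$ is eventually constant along the subsequence. So the limit pair satisfies the claim.

By the marriage theorem, for each $n\in\mathcal N$ there is an injection $j_n$ of $B^{(F)}$ into itself with $j_n(e)\in\{\tau_n(e)\}^+$. Extend it to $B^{(H)}$ by the identity outside $F$. Then $j_n(e)=t_{n,1}(e)$ outside $Z$, and
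$$d\big((j_n(e),1),T_n(e,1)\big)\leq\ell'$$
for a constant $\ell'$ independent of $n,e$. Choose $x\in F\setminus Z^{+L}$ with $d(1,x)>L(\ell'+1)$, and identify $A$ with the subgroup of $\mathcal N$ supported at $x$. The ball $V:=\Ball(1,d(1,x)+L)$ contains $Z$, so each $j_a$, $a\in A$, preserves $B^V$ by \eqref{eq:support}. Partition $B^V$ into the sets
$$E_a:=\{e\in B^V : \psi_1(e)(x)=a\},\qquad a\in A.$$
The points $\Psi(j_a(e),1)$ and $a\Psi(e,1)$ are within $L(\ell'+1)$, so they have the same colour at $x$. Thus $j_a(E_1)\subset E_a$ and $j_{a^{-1}}(E_a)\subset E_1$. We get a bijection $b_a:E_1\to E_a$ such that, for every $e$, either $b_a(e)=j_a(e)$ or $j_{a^{-1}}(b_a(e))=e$. In both cases, $(b_a(e),1)$ is uniformly close to $T_a(e,1)$.

It remains to check that the bijection $A\times E_1\to B^V$, $(a,e)\mapsto b_a(e)$, is a quasi-isometry. As $V$ is finite, $e\mapsto(e,1)$ embeds $B^V$ quasi-isometrically in $B\wr H$. For $e,e'\in E_1$, the distance between $a\Psi(e,1)$ and $a'\Psi(e',1)$ equals $d(a,a')+d(\Psi(e,1),\Psi(e',1))$ up to an error of $2d(1,x)$. So $(a,e)\mapsto T_a(e,1)$ is a quasi-isometric embedding, and $A\times E_1\simeq B^V$.
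\end{proof}

\subsection{Two-ended bases}

\begin{prop}\label{prop:twoends}
If $H$ is two-ended, then $A$ and $B$ are interlaced.
\end{prop}

A \emph{weight} on a set is a non-negative function, regarded as a measure. We shall need to realise weights as counting measures.

\begin{lemma}\label{lem:round}
Let $M$ be an unbounded $C$-coarsely connected space of bounded geometry with integer distances, and let $u:M\to[1/C,C]$ be a weight. There exist a space $\widetilde M$ of bounded geometry with integer distances, a quasi-isometry $\widetilde M\to M$ and a number $r$ such that the image $\nu$ of the counting measure satisfies
$$\nu(S)\leq u(S^{+r})\quad\text{and}\quad u(S)\leq\nu(S^{+r})\qquad\text{for all }S\subset M.$$
All the constants depend only on $C$ and on the bounds for the cardinalities of balls in $M$.
\end{lemma}

\begin{proof}
Choose $D$ so that balls of radius $D/3$ contain at least $C$ points. Let $M'$ be a maximal $D$-separated subset, and move the mass of each point to a nearest point of $M'$. The resulting weight $u'$ on $M'$ is bounded and at least $1$. Joining the points at distance at most $2D+C$ turns $M'$ into an infinite connected graph of bounded degree.

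In a finite rooted subtree, work from the leaves to the root. Let each vertex other than the root send to its parent an amount in $[0,1)$, taken from its own mass $u'$, so that its final mass is a positive integer. Exhaust $M'$ by such subtrees, with roots going to infinity, and take a pointwise limit of the transfers. We obtain a bounded weight $\nu:M'\to\{1,2,\ldots\}$ that arises from $u$ by moving mass a bounded distance. Let $\widetilde M$ consist of $\nu(m)$ copies of each $m\in M'$, where we add $1$ to the distance between any two distinct points.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twoends}]
Two-ended groups are biLipschitz equivalent to $\Z$, so we assume that $H=K=\Z$. Both $A$ and $B$ are infinite, because our wreath products are not exceptional. Below, \emph{uniform} means independent of the indices $j,a,b$.

\textbf{Step 1: splitting the lamps up to quasi-isometry.} We locate each site $y\in K$ at the position $\bar\beta(y)$. Accordingly, for $e\in B^{(K)}$ and an interval $J$, we write $e|_J$ for the restriction of $e$ to $\bar\beta^{-1}(J)$. A pair $\xi=(c,e)$ is \emph{matched} if $e=\phi_p(c)$ for some $p$ or $c=\psi_q(e)$ for some $q$. Either equality implies the other up to an $\ell^1$-error of $L$. We write $\xi^j:=c$ for $j$ even and $\xi^j:=e$ for $j$ odd.

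Increase $R$ so that every interval of length $R$ meets $\bar\beta(K)$ and so that the two properties below hold. The first is Lemma~\ref{lem:local} for $\Phi$ and $\Psi$. The second is obtained by following a path whose arrow stays near $J$.
\begin{itemize}
\item[(A)] For matched pairs $\xi,\zeta$ and a finite interval $J$, the distance between $\xi^{j+1}|_J$ and $\zeta^{j+1}|_J$ is at most $C'|J|\big(1+d(\xi^j|_{J^{+R}},\zeta^j|_{J^{+R}})\big)$, for a fixed constant $C'$.
\item[(B)] If $c,c'$ agree outside an interval $J\ni p$, then $\phi_p(c),\phi_p(c')$ agree outside $J^{+R}$. The same holds for $\psi_q$ when $\bar\beta(q)\in J$.
\end{itemize}
Set $z_j:=3Rj$. For a matched pair $\xi$, define
$$x_j(\xi):=\xi^j|_{[z_{j-1},z_{j+1})},\qquad m_j(\xi):=\Big(\xi^j|_{[z_j+R,\,z_{j+1})},\ \xi^{j+1}|_{[z_j,\,z_{j+1}-R)}\Big).$$
Let $P_j$ and $M_j$ be the sets of all the values of $x_j$ and $m_j$, with their $\ell^1$-metrics. Then $P_j$ is a power of $A$ for $j$ even and of $B$ for $j$ odd, with a bounded positive exponent. The spaces $M_j$ are unbounded and have uniformly bounded geometry.

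By (A), $(m_{j-1},m_j)$ is a coarsely Lipschitz function of $x_j$. Conversely, $(m_{j-1},m_j)$ records $x_j$ outside $[z_j-R,z_j+R)$ and records $\xi^{j+1}$ on $[z_j-2R,z_j+2R)$. So, again by (A), $x_j$ is a coarsely Lipschitz function of $(m_{j-1},m_j)$. Finally, given matched pairs $\xi,\zeta$, let $\chi$ be a matched pair such that $\chi^{j+1}$ equals $\xi^{j+1}$ on $(-\infty,z_j)$ and $\zeta^{j+1}$ on $[z_j,\infty)$. By (A), $(m_{j-1}(\chi),m_j(\chi))$ is uniformly close to $(m_{j-1}(\xi),m_j(\zeta))$. Hence there are a constant $C$ and uniform quasi-isometries
$$\theta_j:P_j\to M_{j-1}\times M_j$$
with $C$-dense images, such that $\theta_j(x_j(\xi))$ is within $C$ of $(m_{j-1}(\xi),m_j(\xi))$ for every matched pair $\xi$. In particular, the $M_j$ are uniformly coarsely connected. Also, if one of $A,B$ is amenable, then so are all the $M_j$ and so is the other. In Steps 2 and 3, we assume that $A$ and $B$ are amenable.

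\textbf{Step 2: a volume inequality.} For each $x\in P_j$, spread a unit mass evenly on $\Ball(\theta_j(x),C)$. This defines a weight $w_j$ on $M_{j-1}\times M_j$ with values in $[1/\Lambda,\Lambda]$, for a uniform $\Lambda$. Given $a<b$, consider on $M_a\times\cdots\times M_b$ the weights
$$W^0:=\prod_{a<j\leq b,\ j\text{ even}}w_j(m_{j-1},m_j),\qquad W^1:=\prod_{a<j\leq b,\ j\text{ odd}}w_j(m_{j-1},m_j).$$
For a subset $S$ of such a product, let $S^{\oplus r}$ be its $r$-neighbourhood for the maximum of the distances between coordinates.

\begin{claim}\label{claim:volume}
There is a uniform $Q$ such that, with $r:=4C$, every finite set $S\subset M_a\times\cdots\times M_b$ satisfies $W^0(S)\leq Q\,W^1(S^{\oplus r})$ and $W^1(S)\leq Q\,W^0(S^{\oplus r})$.
\end{claim}

We prove the first inequality; the second follows in the same way from $\Psi$. If we add a coordinate at one end and multiply $S$ by a point, both sides change by uniformly bounded factors. So we may assume that $a$ is odd and $b$ is even. Then $W^0(S)$ is at most the number of colourings $c$ supported in $[z_a,z_{b+1})$ whose blocks satisfy $(\theta_j(x_j))_{a<j\leq b,\,j\text{ even}}\in S^{\oplus C}$.

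For such a $c$, set $e:=\phi_{z_a}(c)$ and $\xi:=(c,e)$. The fibres of $c\mapsto e$ have uniformly bounded cardinality, because $\Phi$ is a quasi-isometry. By (B), $e$ is determined by the blocks $x_j(\xi)$ with $j$ odd and $a\leq j\leq b+1$. The blocks $x_{a-1}(\xi)$ and $x_{b+2}(\xi)$ are trivial, so $m_{a-1}(\xi)$ and $m_{b+1}(\xi)$ lie within $C$ of two points $o,o'$ that do not depend on $c$. It follows that
$$(\theta_j(x_j(\xi)))_{a\leq j\leq b+1,\ j\text{ odd}}\in(\{o\}\times S\times\{o'\})^{\oplus3C}.$$
So the number of possible colourings $e$ is at most the $W^1$-mass of $(\{o\}\times S\times\{o'\})^{\oplus4C}$. This mass is at most a uniform multiple of $W^1(S^{\oplus4C})$, which proves the claim.

\textbf{Step 3: the weights split at infinity.} For two sequences of weights, write $\mu_j\approx\nu_j$ if there are $r'\geq0$ and $\eta_j\to1$ (as $j\to+\infty$) such that $\mu_j(S)\leq\eta_j\nu_j(S^{+r'})$ and $\nu_j(S)\leq\eta_j\mu_j(S^{+r'})$ for all large $j$ and all finite $S$. This is an equivalence relation. It is compatible with tensor products, as one sees by arguing slice by slice.

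\begin{claim}\label{claim:split}
There are weights $u_j$ on $M_j$, for $j\geq1$, uniformly bounded away from $0$ and $\infty$, such that $w_j\approx u_{j-1}\otimes u_j$.
\end{claim}

For $j\geq0$, choose a non-empty finite set $F_j\subset M_j$ with $|F_j^{+r}|\leq(1+2^{-j})|F_j|$. Each coordinate appears in at most one factor of $W^0$ and of $W^1$. So replacing a factor $F_j$ of a product set with $F_j^{+r}$ multiplies its mass by at most $1+\Lambda^22^{-j}$, and the product of these numbers converges. Consequently, in Claim~\ref{claim:volume} we need not thicken the factors of the form $F_j$, provided that we increase $Q$.

Set $\mu_j:=w_j(F_{j-1}\times F_j)$ and $\hat w_j:=w_j/\mu_j$. On $M_j$, consider the weights
$$v_j(m):=\hat w_j(F_{j-1}\times\{m\}),\qquad v'_j(m):=\hat w_{j+1}(\{m\}\times F_{j+1}).$$
Both give mass $1$ to $F_j$, and their values are within a factor $\Lambda^2$ of $1/|F_j|$.

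First apply Claim~\ref{claim:volume} to $\mathbf F:=F_0\times\cdots\times F_b$. It shows that
$$\frac{W^0(\mathbf F)}{W^1(\mathbf F)}=\prod_{j=1}^b\left(\frac{\mu_j}{|F_{j-1}||F_j|}\right)^{(-1)^j}\in[1/Q,Q].$$
Therefore the numbers defined by $\sigma_0:=|F_0|$ and $\sigma_{j-1}\sigma_j=\mu_j$ satisfy $\sigma_j/|F_j|\in[1/Q,Q]$. So $u_j:=\sigma_jv_j$ is uniformly bounded away from $0$ and $\infty$.

Next, let $I\subset[2,b-1]$ be a set of integers that are congruent modulo $4$. Form $S$ from $\mathbf F$ by replacing $F_{j-1}\times F_j$ with an arbitrary non-empty finite set $S_j\subset M_{j-1}\times M_j$, for each $j\in I$. If these integers are even, then
$$\frac{W^0(S)}{W^0(\mathbf F)}=\prod_{j\in I}\hat w_j(S_j),\qquad\frac{W^1(S)}{W^1(\mathbf F)}=\prod_{j\in I}(v_{j-1}\otimes v'_j)(S_j).$$
If they are odd, exchange $W^0$ and $W^1$. In both cases, Claim~\ref{claim:volume} yields
$$\prod_{j\in I}\frac{\hat w_j(S_j)}{(v_{j-1}\otimes v'_j)(S_j^{\oplus r})}\leq Q^2\qquad\text{and}\qquad\prod_{j\in I}\frac{(v_{j-1}\otimes v'_j)(S_j)}{\hat w_j(S_j^{\oplus r})}\leq Q^2.$$
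As $b$, $I$ and the $S_j$ are arbitrary, for each $\eps>0$ there are only finitely many $j$ for which one of the two ratios can exceed $1+\eps$. That is, $\hat w_j\approx v_{j-1}\otimes v'_j$. Testing the same inequalities on the sets $F_{j-1}\times S'$, and using $|F_{j-1}^{+r}|/|F_{j-1}|\to1$, we get $v_j\approx v'_j$. Thus $w_j\approx\mu_j\,v_{j-1}\otimes v_j=u_{j-1}\otimes u_j$, as claimed.

\textbf{Step 4: passing to a limit.} In the amenable case, let $\widetilde M_j\to M_j$ be given by Lemma~\ref{lem:round} for $u_j$. In the non-amenable case, set $\widetilde M_j:=M_j$. Given $r'$, form a bipartite graph by joining a point of $P_j$ and a point of $\widetilde M_{j-1}\times\widetilde M_j$ when their images in $M_{j-1}\times M_j$ are within $r'$. For a suitable uniform $r'$, there are $\eta_j\to1$ such that every finite set $X$, on either side, has at least $|X|/\eta_j$ neighbours. In the amenable case, this follows from Claim~\ref{claim:split}, since the two counting measures have images $\approx w_j$ and $\approx u_{j-1}\otimes u_j$. In the non-amenable case, it holds with $\eta_j=1$, because there are only finitely many possible groups $P_j$ and the quasi-isometries $\theta_j$ are uniform.

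Choose basepoints in the spaces $\widetilde M_j$, and base $P_j$ at a neighbour of the basepoint of $\widetilde M_{j-1}\times\widetilde M_j$. For each $j\in\Z$, let $M^\omega_j$ and $P^\omega_j$ be the ultralimits, without rescaling, of $\widetilde M_{j+2k}$ and $P_{j+2k}$ as $k\to\infty$. Then $P^\omega_j$ is a power of $A$ or of $B$, according to the parity of $j$, with a bounded positive exponent. The limit bipartite graph is locally finite, and it satisfies the marriage condition on both sides. A perfect matching is a bijection $P^\omega_j\to M^\omega_{j-1}\times M^\omega_j$ that is a uniform quasi-isometry, hence uniformly biLipschitz.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Item (iii) is Proposition~\ref{prop:oneended}. The three items cover all the infinite groups $H$. So it suffices to show that the conditions in (i) and (ii) are necessary, and that they produce local isomorphisms (Lemma~\ref{lem:aptolic}).

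(i) Suppose that the wreath products are quasi-isometric. By Theorem~\ref{thm:proj}, either both are exceptional or neither is. In the first case, $A^r\simeq B^s$ for some $r,s$ by \cite{EFWII}, so $A,B$ are interlaced. In the second case, apply Theorem~\ref{thm:proj} and Proposition~\ref{prop:twoends}. Conversely, let $(M_j)$ and $(r_j)$ be as in Definition~\ref{def:main}. Choose basepoints in the $M_j$. After translating in the groups $A^{r_j}$ and $B^{r_j}$, the equivalences preserve basepoints. Cut one copy of $\Z$ into consecutive intervals of lengths $r_j$ with $j$ even, and another one into consecutive intervals of lengths $r_j$ with $j$ odd. The composition
$$A^{(\Z)}=\bigoplus_{j\text{ even}}A^{r_j}\longrightarrow\bigoplus_{j\in\Z}M_j\longrightarrow\bigoplus_{j\text{ odd}}B^{r_j}=B^{(\Z)}$$
is a local isomorphism over a quasi-isometry that sends the $j$th interval into the $(j+1)$th. We conclude because $H\simeq\Z\simeq K$.

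(ii) If the wreath products are quasi-isometric, then so are $H,K$ by Theorem~\ref{thm:proj}. Divisibility follows from Proposition~\ref{prop:oneended} and Lemmas~\ref{lem:aptolic} and~\ref{lem:divide} when $H$ is one-ended, and from Proposition~\ref{prop:manyends}, applied in both directions, otherwise.

For the converse, we combine the duplication of lamps from \cite{GT} with Pe\l czy\'nski's decomposition trick for Banach spaces. By Theorem~\ref{thm:Whyte}, we may assume that $K=H$. Write $M\equiv M'$ if there is a local isomorphism $M^{(H)}\to M'^{(H)}$ over the identity. This relation is compatible with products. By Theorem~\ref{thm:Whyte} again, the projection $H\times\Z_2\to H$ is close to a bijection, so $M\equiv M\times M$ for every pointed space $M$. If $A^k\simeq B\times M$, then
$$A\equiv A^k\equiv B\times M\equiv B\times B\times M\equiv B\times A^k\equiv B\times A.$$
By symmetry $B\equiv A\times B$, and therefore $A\equiv B$.
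\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amenable}]
Set $\kappa:=\log_AB$. If $A^u\mid B^v$, then $u\leq\kappa v$ by definition. If $B^v\mid A^u$, then $\kappa v\leq u$. Indeed, $A^j\mid B^k$ implies $A^{jv}\mid A^{ku}$, hence $jv\leq ku$ as $A$ is not paradoxical.

Theorem~\ref{thm:main} provides a local isomorphism over some $\beta$. By Lemma~\ref{lem:divide}, every non-empty finite set $V\subset K$ satisfies
$$|\beta^{-1}(V)|\leq\kappa|V^{+R}|\qquad\text{and}\qquad\kappa|V|\leq|\beta^{-1}(V^{+R})|.$$
So $0<\kappa<\infty$. The fibres of $\beta$ have bounded cardinality and $|V^{+R}\setminus V|=O(|V^{+1}\setminus V|)$, so $\beta$ is quasi-$\kappa$-to-one. The first paragraph gives $\log_BA\leq1/\kappa$. The relation $B^V\mid A^{\beta^{-1}(V^{+R})}$, along a F\o lner sequence, gives the reverse inequality.

If $A^r\simeq B^s$, then $\kappa=r/s$. Conversely, a quasi-$(r/s)$-to-one quasi-isometry gives partitions as in Theorem~\ref{thm:Whyte}. Applying a pointed equivalence $A^r\to B^s$ on each piece defines a local isomorphism.
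\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:same}]
A biLipschitz bijection $H\to K$ induces a local isomorphism. The converse follows from Theorem~\ref{thm:Whyte}, together with Theorem~\ref{thm:main}(ii) if $H$ is non-amenable and with Theorem~\ref{thm:amenable} if $H$ is amenable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Carnot}]
Let $m(A)$ be the vector of multiplicities of the primes in $|A|$, or of the indecomposable direct factors in the Lie algebra of $\mathbb A$. The latter is well defined by the Krull--Schmidt theorem. This vector is additive under products. We claim that $A\mid B$ implies $m(A)\leq m(B)$, and that $m(A)=m(B)$ implies $A\simeq B$. For finite groups this is clear.

For lattices, an equivalence $B\simeq A\times M$ identifies $M$ with a subset of $B$. Passing to asymptotic cones, we get a biLipschitz embedding $f:\mathbb B\to\mathbb A\times\mathbb B$, for Carnot--Carath\'eodory metrics, whose image is invariant under $\mathbb A\times\{1\}$. By Pansu's theorem \cite{Pan}, at some point the blow-ups of $f$ converge locally uniformly to a homomorphism. The blow-ups are uniformly biLipschitz, they fix the identity, and their images contain $\mathbb A\times\{1\}$. So the limit is injective and its image contains $\mathbb A\times\{1\}$. Thus $\mathbb A$ is a direct factor of $\mathbb B$.

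If $m(A)=m(B)$, then $A,B$ are lattices in the same Carnot group. After applying a dilation to $B$, they have the same covolume. The marriage theorem, applied to the intersection graph of two tilings by bounded fundamental domains, gives a bijection $A\to B$ of bounded displacement. This proves our claim.

In particular, $A$ is not paradoxical. Moreover $\log_AB\cdot m(A)\leq m(B)$ and $\log_BA\cdot m(B)\leq m(A)$. If the wreath products are quasi-isometric, Theorem~\ref{thm:amenable} forces $m(B)=\log_AB\cdot m(A)$. So $\log_AB$ is a rational number $r/s$, and $A^r\simeq B^s$. The last sentence of Theorem~\ref{thm:amenable} concludes the proof.
\end{proof}

\section{Further results and open questions}

\paragraph{Interlaced groups without equivalent powers.} From now on, $A:=\Z_2\wr\Z$. We rely on three known facts.
\begin{itemize}
\item A self-quasi-isometry of $A$ lies at a distance bounded in terms of its constants from one of the form $(c,p)\mapsto(\phi_p(c),\beta(p))$ \cite{EFWII}.
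\item If it is quasi-$\kappa$-to-one, then $\kappa\in2^\Z$ (\cite{Dym}; see the introduction of \cite{GT}).
\item The asymptotic cones of $A$ have covering dimension $1$ \cite{BDL,DH}.
\end{itemize}
In the next lemma, the topological step is an argument of Kuperberg, Kuperberg and Transue \cite{KKT}, and the passage from cones to groups follows Kapovich, Kleiner and Leeb \cite{KKL}.

\begin{lemma}\label{lem:product}
Up to permuting the factors, every quasi-isometry $f=(f_1,\ldots,f_r)$ of $A^r$ is at bounded distance from a product of quasi-isometries of $A$.
\end{lemma}

\begin{proof}
Assume that $r\geq2$. First consider the induced homeomorphism $f:Z^r\to Z^r$ of an asymptotic cone. As $\dim Z=1$, continuous maps from closed subsets of $Z$ to the circle extend to $Z$. Every $x\in Z$ lies on arbitrarily small embedded circles $\gamma$, namely limits of loops that switch two distant lamps alternately.

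Single out the $i$th factor and fix $z\in Z^{r-1}$. The circle $\gamma$ is a retract of $Z$, so some map from $Z^r$ to the circle has degree $1$ on the loop $f(\gamma\times\{z\})$. This loop is homotopic to the concatenation of its coordinate loops. Hence, for some $j$, a map from $Z$ to the circle has non-zero degree on $f_j(\gamma\times\{z\})$. For every $z'$, the homotopic loop $f_j(\gamma\times\{z'\})$ must meet $f_j(\gamma\times\{z\})$. Otherwise we could keep our map on the latter, make it constant on the former, and extend it to $Z$. Shrinking $\gamma$, we find $j$ such that $f_j(x,\cdot)$ is constant.

This index is unique, since a cube of dimension $r-1$ does not embed in $Z^{r-2}$. The set of the points $x$ with a given index is closed and $Z$ is connected, so the index does not depend on $x$. Thus, in every cone, $f$ is a product of homeomorphisms up to a permutation.

Return to $A^r$. An \emph{$i$-pair} is a pair of points that differ only in the $i$th coordinate. Its \emph{type} is the coordinate in which their images are farthest apart. By the above and an ultralimit argument, there is a $D$ with the following property. Every $i$-pair of length at least $D$ has a unique type, and two such pairs have the same type when their union has diameter at most ten times the smaller length. By repeatedly doubling lengths, any two $i$-pairs of length at least $D$ are linked by a chain of such comparisons. So the type depends only on $i$, and it gives the permutation in every cone. We may assume that it is $i$.

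The maps $f_i(\cdot,z):A\to A$ are then uniform quasi-isometric embeddings. They are uniformly coarsely surjective, because all their rescaled ultralimits are surjective. They are also at finite distance from each other. So it remains to see that a quasi-isometry $(c,p)\mapsto(\phi_p(c),\beta(p))$ of $A$ at finite distance from the identity is within a distance bounded in terms of its constants.

For such a map, $\phi_p(c)(x)=c(x)$ when $|p-x|$ is large enough. Switch the lamp at $x$ along a path that starts and ends far to the right, with its arrow in $[x,\infty)$. The image path changes the colour at $x$, so $x$ is uniformly close to $\beta([x,\infty))$. Likewise it is uniformly close to $\beta((-\infty,x])$, and therefore to $\beta(x)$. Finally, if $|p-x|$ exceeds a uniform constant, we can move the arrow from $p$ to infinity, away from $x$, without changing $\phi_p(c)(x)$. So $\phi_p(c)(x)=c(x)$ for all such $x$, as required.
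\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
For $t\in[4,8)$, let $A_t$ be the space given by Lemma~\ref{lem:round} for the constant weight $t$ on $A$. If $tt'$ is an integer $k$, the marriage theorem gives $A_t\times A_{t'}\simeq A^2\times\Z_k$ with uniform constants. The elements of $A$ with an even number of lit lamps form a subgroup of index $2$ isomorphic to $A$, so $A\times\Z_2\simeq A$. Hence $A^2\times\Z_k\simeq A^2$ for $k\in\{16,32\}$, and $A^2\times\Z_k\simeq B^2$ for $k\in\{18,36\}$.

Starting from $t_0:=4$, define $t_j\in[4,8)$ for all $j\in\Z$ by requiring that $t_{j-1}t_j\in2^\Z$ for $j$ even and $t_{j-1}t_j\in9\cdot2^\Z$ for $j$ odd. These products lie in $[16,64)$, so the spaces $M_j:=A_{t_j}$ show that $A$ and $B$ are interlaced. The resulting local isomorphism over $\Z$ fixes the trivial colouring. Applied along parallel lines, it gives a local isomorphism over $\Z^d$.

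Suppose that $A^r\simeq B^s=A^s\times\Z_3^s$. Comparing the dimensions of asymptotic cones gives $r=s$. So $A^r$ has a quasi-$3^r$-to-one self-quasi-isometry. This property survives bounded perturbations \cite{GTscaling}, so by Lemma~\ref{lem:product} we may take this map to be a product $f_1\times\cdots\times f_r$. Choose a F\o lner sequence $(F_k)$ in $A$ along which each ratio $|f_i^{-1}(F_k)|/|F_k|$ converges, say to $\kappa_i$. Testing the definition on $F_k^r$ gives $\kappa_1\cdots\kappa_r=3^r$. Testing it on $V\times F_k^{r-1}$, dividing by $|F_k|^{r-1}$ and letting $k\to\infty$ shows that $f_1$ is quasi-$\kappa_1$-to-one. The same holds for the other factors. So every $\kappa_i$ lies in $2^\Z$, a contradiction.
\end{proof}

\paragraph{One-ended amenable bases.} Over $\Z^d$, interlacing is sufficient for the wreath products to be quasi-isometric, and $\log_AB\cdot\log_BA=1$ is necessary for non-paradoxical lamps. Our proof that interlacing is necessary uses that $\Z$ is separated by bounded sets, and it does not extend to $d\geq2$.

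\begin{question}\label{q:last}
Are there finitely generated groups $A,B$ such that $A\wr\Z^2$ and $B\wr\Z^2$ are quasi-isometric while $A\wr\Z$ and $B\wr\Z$ are not?
\end{question}

The two lamp groups of Theorem~\ref{thm:example} are quasi-isometric, which leaves the following possibility open.

\begin{question}
If $A$ and $B$ are interlaced, must some power of $A$ be quasi-isometric to some power of $B$?
\end{question}

\end{document}
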